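\documentclass[preprint]{elsarticle}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newdefinition{definition}[theorem]{Definition}
\newdefinition{notation}[theorem]{Notation}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{The Ramsey number of highly connected subgraphs for many colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r_c(k)$ be the least $n$ such that every $c$-edge-coloring of $K_n$ has a monochromatic $k$-connected subgraph.
In 1983, Matula proved that $2ck+1\le r_c(k+1)<\frac{10}{3}ck+1$.
We show that
\[
(3k-1)c-O(kc^{0.525})\le r_c(k+1)\le (3k-1)c-k+1
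\]
for all $c,k\ge 2$, with an absolute implied constant.
When $c$ is large in terms of $k$, we prove that $r_c(k+1)$ is exactly the bound given by counting edges.
In particular, $r_c(k+1)=(3k-1)c-k+1$ for all large multiples $c$ of $k$, and for all large $c$ if $k\le 11$.
\end{abstract}

\maketitle

\section{Introduction}

Ramsey's theorem \cite{Ramsey30} guarantees a monochromatic clique of any given order in every large edge-colored complete graph.
If we ask only for a highly connected monochromatic subgraph, then linearly many vertices are enough, because Mader \cite{Mader72} showed in 1972 that average degree $4k$ forces a $(k+1)$-connected subgraph.
One may therefore hope to find these Ramsey numbers asymptotically, or even exactly.

Let $r_c(k)$ be the least $n$ such that every coloring of $E(K_n)$ with $c$ colors has a monochromatic $k$-connected subgraph.
The formulas are simpler for $(k+1)$-connected subgraphs, and we use this normalization throughout.
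In 1983, Matula \cite{Mat83} computed some exact values and proved the following bounds.

\begin{theorem}[Matula]
For $c\ge 2$ and $k\ge 1$, we have $2ck+1\le r_c(k+1)<\frac{10}{3}ck+1$.
\end{theorem}

Later work has concentrated on the order of the monochromatic subgraph.
For two colors, Bollob\'as and Gy\'arf\'as \cite{BG08} conjectured that $n>4k$ forces a $(k+1)$-connected one on at least $n-2k$ vertices.
Lo, Wu, and Xie \cite{LWX} disproved this and found the correct threshold for large $k$.
They named Matula's bound and the multicolor case as directions for further work.
Liu, Morris, and Prince \cite{LMP09} studied the order for more colors, and they too obtained the lower bound $2ck+1$.
We know of no published construction with a leading constant greater than $2$.

The upper bound comes from counting edges.
Let $\ex(n,k)$ be the maximum number of edges in an $n$-vertex graph with no $(k+1)$-connected subgraph. Then
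\begin{equation}\label{count}
r_c(k+1)\le \min\Big\{n:\binom n2>c\cdot\ex(n,k)\Big\}.
\end{equation}
Mader \cite{Mader79} conjectured that $\ex(n,k)\le\frac{3k-1}{2}(n-k)$ for large $n$.
Bounds toward this were given by Yuster \cite{Yuster03}, Bernshteyn and Kostochka \cite{BK16}, and Krone \cite{Krone} (also see \cite{Carmesin}).
The best of them, due to Krone, yields $r_c(k+1)\le 3.109\,ck$.

Our main result determines $r_c(k+1)$ asymptotically as $c\to\infty$, uniformly in $k$.
It also shows that \eqref{count} is an equality when $c$ is large.

\begin{theorem}\label{main}
Let $c,k\ge 2$ be integers.
\begin{enumerate}
\item $r_c(k+1)\le (3k-1)c-k+1$.
\item $r_c(k+1)\ge (3k-1)c-Kkc^{0.525}$, where $K$ is an absolute constant.
\item If $c$ is sufficiently large in terms of $k$, then equality holds in \eqref{count}, and
\[
r_c(k+1)=(3k-1)c-k+1-j,
\]
where the integer $j$ depends only on $k$ and on $c \bmod k$, and $0\le j\le \frac{k^2}{12k-4}$.
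Moreover, $j=0$ if $k\le 11$ or $k\mid c$.
\end{enumerate}
\end{theorem}

For example, $r_c(3)=5c-1$, $r_c(4)=8c-2$, and $r_c(5)=11c-3$ for all large $c$.
Part (3) comes from a decomposition theorem: for large $n$, the graph $K_n$ is the union of $\lceil\binom n2/\ex(n,k)\rceil$ graphs with no $(k+1)$-connected subgraph.
For $k=1$, this is the classical fact that $K_n$ is the union of $\lceil n/2\rceil$ forests.

Note that parts (1) and (3) need the edge bound conjectured by Mader.
The published estimates do not suffice, so we include a complete proof of it (Corollary~\ref{edges}).
The only deep results that we quote are a theorem on prime gaps, for part (2), and a design theorem of Keevash, for part (3).

In Section 2, we collect the structural facts that we need.
We prove Theorem~\ref{main}(1) in Section 3, give an explicit coloring for Theorem~\ref{main}(2) in Section 4, and prove Theorem~\ref{main}(3) in Section 5.

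\section{Structures of graphs without $(k+1)$-connected subgraphs}

From now on, $k\ge2$.
A graph is $(k+1)$-connected if it has at least $k+2$ vertices and remains connected after any $k$ or fewer vertices are deleted.
For short, we call a graph {\bf fragile} if it has no $(k+1)$-connected subgraph.
We write $|G|$ and $e(G)$ for the numbers of vertices and edges of $G$, and $[m]$ for $\{1,\dots,m\}$.

\begin{prop}\label{basic}
\quad
\begin{enumerate}
\item If $G$ is fragile and $|G|\ge k+2$, then $V(G)$ has a partition $(A_1,S,A_2)$ such that $|S|=k$, both $A_i$ are non-empty, and no edge joins $A_1$ to $A_2$.
\item If two fragile graphs share at most $k$ vertices, and these vertices are independent in both graphs, then their union is fragile.
\item The join of an independent $k$-set and a clique of order at most $k$ is fragile.
\item For a positive integer $d$, every $dk$-degenerate graph is the union of $d$ fragile graphs.
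\end{enumerate}
\end{prop}

\begin{proof}
For (1), take a cut of size at most $k$ and enlarge it, keeping two separated vertices outside it.
For (2), a $(k+1)$-connected subgraph cannot have vertices on both sides of the common set, so it lies in one of the two graphs.
For (3), the vertices of the independent set have degree at most $k$, and there are at most $k$ other vertices.
For (4), order the vertices so that each has at most $dk$ earlier neighbors, and split the edges to them into $d$ groups of size at most $k$.
This gives $d$ graphs that are $k$-degenerate, and hence fragile.
\end{proof}

We record the separations of a fragile graph in a matrix.

\begin{notation}\label{nota}
Let $G=(V,E)$ be a fragile graph on $k+x$ vertices.
\begin{enumerate}
\item Matrices are real and symmetric, and inequalities between matrices or vectors are entrywise.
We write $z(X)=\sum_{u\in X}z_u$ and $P(X,Y)=\sum_{u\in X,\,v\in Y}P_{uv}$.
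The all-ones matrix is $J$.
\item Let $M_{uv}=1$ if $u=v$ or $uv\in E$, and $M_{uv}=0$ otherwise. We use the same letter for the restrictions of $M$.
If $P\ge M$, then $M/P$ is the entrywise quotient, taken to be $0$ where $M_{uv}=0$. Note that $M/P\le M\le P$.
\item Given $(A_1,S,A_2)$ as in Proposition~\ref{basic}(1), let $V_i=A_i\cup S$, $G_i=G[V_i]$, and $x_i=|A_i|$. Thus $x=x_1+x_2$.
Given also $\beta_1,\beta_2>0$ with $\beta_1+\beta_2=1$, and a vector $z$ on $V$, let $z_i$ be the vector on $V_i$ that equals $z$ on $A_i$ and $\beta_i z$ on $S$.
Thus $z_1(V_1)+z_2(V_2)=z(V)$.
\end{enumerate}
\end{notation}

The matrix in the next lemma resembles a certificate for the Lov\'asz theta function \cite{Lovasz79}.

\begin{lemma}\label{small}
Let $G$ be a fragile graph on $k+x$ vertices, where $x\ge1$, and let $w$ be a vector on $V$ with positive entries.
There is a matrix $W\ge M$ such that $W-J$ is positive semidefinite, $(W-J)w=0$, and
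\[
(M/W)(V,V)\le k^2+2kx+1.
\]
\end{lemma}

\begin{proof}
We use induction on $x$. If $x=1$, take $W=J$.
Otherwise, take a partition $(A_1,S,A_2)$ and let $\beta_i=w(A_i)/w(A_1\cup A_2)$.
Then $w_i(V_i)=\beta_iw(V)$.
Let $W_i$ be the matrix given by induction for $G_i$ and $w_i$, and define
\[
W=\begin{cases}
W_i/\beta_i & \text{on } A_i\times A_i,\\
W_i & \text{on } A_i\times S,\\
\beta_1W_1+\beta_2W_2 & \text{on } S\times S,\\
0 & \text{on } A_1\times A_2.
\end{cases}
\]
Clearly $W\ge M$. For every real vector $z$, the Cauchy--Schwarz inequality gives
\[
z^TWz=\sum_{i=1}^2\frac{z_i^TW_iz_i}{\beta_i}\ge\sum_{i=1}^2\frac{z_i(V_i)^2}{\beta_i}\ge z(V)^2,
\]
with equality throughout when $z=w$.
Hence $W-J$ is positive semidefinite and $(W-J)w=0$.

On $A_i\times A_i$ we have $M/W=\beta_iM/W_i$.
On $A_i\times S$ we have $M/W\le\beta_iM/W_i+(1-\beta_i)J$.
On $S\times S$ we have $M/W\le\beta_1M/W_1+\beta_2M/W_2$ by convexity. Therefore
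\[
(M/W)(V,V)\le\sum_{i=1}^2\big(\beta_i(k^2+2kx_i+1)+2(1-\beta_i)kx_i\big)=k^2+2kx+1.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}(1)}

We bound the number of edges by an induction in which Lemma~\ref{small} handles the small sides of the separations.
Three features of the argument appear in the work of Krone \cite{Krone}, which builds on that of Carmesin \cite{Carmesin}: counting ordered pairs together with loops, carrying a correction term that decays as the graph grows, and applying the Cauchy--Schwarz inequality across a separation.

Let $\varphi(s)=2$ for $0\le s\le1$, and $\varphi(s)=s+1/s$ for $s\ge1$.
Let $\varphi_{uv}(s)=\varphi(s)$ if $M_{uv}=1$, and $\varphi_{uv}(s)=s$ otherwise.
These functions are non-decreasing.
The {\bf cost} of a matrix $P\ge0$ is
\[
\Gamma(P)=\sum_{(u,v)\in V^2}\varphi_{uv}(P_{uv}).
\]
If $P\ge M$, then $\varphi_{uv}(P_{uv})=(P+M/P)_{uv}$ for all $u,v$.

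\begin{lemma}\label{large}
Let $G$ be a fragile graph on $k+x$ vertices, where $x>k$. There is a matrix $P\ge M$ such that
\begin{enumerate}
\item $z^TPz\ge\frac kx\,z(V)^2$ for every vector $z\ge0$;
\item $\Gamma(P)\le 6kx+k\varphi(k^2/x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to find $P\ge0$ satisfying (1) and (2).
Indeed, replacing $P$ by the entrywise maximum of $P$ and $M$ preserves (1) and does not change the cost.

We use induction on $x$. Take a partition $(A_1,S,A_2)$, and let
\[
\beta_i=\frac{x_i}{x},\qquad \gamma_i=\min\Big\{1,\frac{x_i}{\min\{x,k^2\}}\Big\}.
\]
Then $\beta_i\le\gamma_i\le\min\{1,x_i/k\}$.
If $x_i>k$, let $P_i$ be the matrix given by induction for $G_i$.
If $x_i\le k$, let $P_i=\frac{k}{x_i}W$, where $W$ is given by Lemma~\ref{small} for $G_i$ and the vector $w$ that equals $1$ on $A_i$ and $\gamma_i$ on $S$.
In both cases $P_i\ge M$, and $P_i$ satisfies (1) for $G_i$. Define
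\[
P=\begin{cases}
P_i & \text{on } A_i\times A_i,\\
\beta_iP_i & \text{on } A_i\times S,\\
\beta_1^2P_1+\beta_2^2P_2 & \text{on } S\times S,\\
0 & \text{on } A_1\times A_2.
\end{cases}
\]
For $z\ge0$ we have
\[
z^TPz=\sum_{i=1}^2z_i^TP_iz_i\ge\sum_{i=1}^2\frac{k}{x_i}z_i(V_i)^2\ge\frac kx\,z(V)^2,
\]
which is (1). To prove (2), we first treat each side separately.

\begin{claim}\label{side}
For $i=1,2$, the quantity
\[
B_i=\sum_{(u,v)\in V_i^2\setminus S^2}\varphi_{uv}(P_{uv})+(\gamma_i^2P_i+M/P_i)(S,S)
\]
is at most $6kx_i+k\varphi(k^2/x_i)-(1-\gamma_i^2)k^3/x_i$.
\end{claim}

Suppose first that $x_i>k$. Since $P\le P_i$ on $V_i^2\setminus S^2$, we have $B_i\le\Gamma(P_i)-(1-\gamma_i^2)P_i(S,S)$.
By (1), $P_i(S,S)\ge k^3/x_i$, and the claim follows.

Now suppose $x_i\le k$. Write $A=A_i$, $y=x_i$, $\gamma=\gamma_i$, $\tau=y/k$, and $\theta=\gamma/\tau$. Thus $\tau,\theta\le1$ and $P_i=W/\tau$.
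Summing $(W-J)w=0$ over $A$ gives
\[
\gamma\,(W-J)(A,S)=-(W-J)(A,A)\le0,
\]
so $W(A,S)\le ky$.
On $A\times S$ we have $P=\beta_iW/\tau\le W$. Since $M/W\le W$, each pair $(u,v)\in A\times S$ satisfies
\[
\varphi_{uv}(P_{uv})\le (W+M/W)_{uv}\le\big((2-\tau)W+\tau M/W\big)_{uv}.
\]
Also, $\frac1\tau w^TWw=P_i(A,A)+2\theta W(A,S)+\gamma^2P_i(S,S)$. Hence
\begin{align*}
B_i&\le\frac1\tau w^TWw+\tau\,(M/W)(V_i,V_i)+2(2-\tau-\theta)W(A,S)\\
&\le\frac1\tau(y+\gamma k)^2+\tau(k^2+2ky+1)+2(2-\tau-\theta)ky\\
&=6ky+\frac yk+\frac{\gamma^2k^3}{y}.
\end{align*}
As $k\varphi(k^2/y)=k^3/y+y/k$, this proves Claim~\ref{side}.

Next let $u,v\in S$. Write $s_i=(P_i)_{uv}$ and $s=P_{uv}=\beta_1^2s_1+\beta_2^2s_2$.
If $M_{uv}=0$, then $\varphi_{uv}(s)\le\gamma_1^2s_1+\gamma_2^2s_2$.
If $M_{uv}=1$, then
\begin{equation}\label{SS}
\varphi(s)\le2+\sum_{i=1}^2\frac{(\gamma_is_i-1)^2}{s_i}=\sum_{i=1}^2\Big(\gamma_i^2s_i+\frac1{s_i}\Big)-2(\gamma_1+\gamma_2-1).
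\end{equation}
This is trivial if $s\le1$. If $s>1$, then $0<s-1\le\sum_i\beta_i(\gamma_is_i-1)$.
The Cauchy--Schwarz inequality gives $(s-1)^2\le s\sum_i(\gamma_is_i-1)^2/s_i$, which is \eqref{SS}.

The last term of \eqref{SS} is at most $0$. We keep it only for the $k$ pairs with $u=v$.
By Claim~\ref{side},
\[
\Gamma(P)\le6kx+2k+\sum_{i=1}^2\Big(k\varphi(k^2/x_i)-(1-\gamma_i^2)\frac{k^3}{x_i}-2k\gamma_i\Big).
\]
If $x\ge k^2$, then $\gamma_i=\min\{1,x_i/k^2\}$, and both terms of the sum are $0$.
If $x<k^2$, then $\gamma_i=x_i/x$, and the sum is $x/k+k^3/x-2k$.
In both cases we obtain (2).
\end{proof}

Exactly $2e(G)+k+x$ ordered pairs have $M_{uv}=1$, and each contributes at least $2$ to the cost.
Thus we have the following corollary.

\begin{coro}\label{edges}
If $x=n-k>k$, then
\[
2\ex(n,k)\le(3k-1)x+\frac{(\max\{k^2-x,0\})^2}{2kx}.
\]
\end{coro}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
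Let $n=(3k-1)c-k+1$ and $x=n-k$. Then $x\ge ck>k$ and $c(3k-1)x=n(n-1)-k(k-1)$.
By Corollary~\ref{edges},
\begin{equation}\label{over}
2c\cdot\ex(n,k)\le n(n-1)-k(k-1)+\frac{(k^2-k)^2}{2k^2}<n(n-1).
\end{equation}
The result follows from \eqref{count}.
\end{proof}

\section{The construction}

In this section, we prove Theorem~\ref{main}(2).
Let $f(n)$ be the least number of fragile graphs whose union is $K_n$.
Subgraphs of fragile graphs are fragile, so $f$ is non-decreasing, and $r_c(k+1)>n$ if and only if $f(n)\le c$.

Liu, Morris, and Prince \cite{LMP09} combined the lines of an affine plane with one small separator for each color, in order to bound the order of a highly connected subgraph.
We use three planes in a cyclic arrangement, so that each plane supplies the separators for another one.

\begin{lemma}\label{planes}
For every prime $q$, we have $f(3kq)\le q+4+f(q\lceil k/q\rceil)$.
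\end{lemma}

\begin{proof}
Let the vertex set be the union of the sets $V_j=\{j\}\times[k]\times\Z_q$, where $j\in\Z_3$.
For $i,b\in\Z_q$, let
\[
H_j^i=\{(j,a,i):a\in[k]\},\qquad L_j^{i,b}=\{(j,a,ia+b):a\in[k]\}.
\]
The sets $H_j^i$ partition $V_j$. For each fixed $i$, so do the sets $L_j^{i,b}$.

We define a graph $G_i$ for each $i\in\Z_q$.
For all $j$ and $b$, make $L_j^{i,b}\setminus H_j^i$ a clique, and join it completely to $H_{j+1}^i$.
Then $G_i$ is the disjoint union of three graphs, on the sets $(V_j\setminus H_j^i)\cup H_{j+1}^i$.
Each consists of cliques of order at most $k$ joined to one independent $k$-set.
By Proposition~\ref{basic}(2) and (3), $G_i$ is fragile.

An edge $uv$ that lies in none of the $G_i$ is of one of three kinds.
\begin{enumerate}
\item $u\in V_j$ and $v\in V_{j+1}$. If $v\in H_{j+1}^i$, then $u\in H_j^i$, since $uv\notin E(G_i)$. Orient the edge from $u$ to $v$.
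\item $u=(j,a,y)$ and $v=(j,a',y')$ with $a\not\equiv a'\pmod q$. Then $u,v\in L_j^{i,b}$ for some $i,b$, so one of them lies in $H_j^i$. Orient the edge away from that vertex.
\item $u=(j,a,y)$ and $v=(j,a',y')$ with $a\equiv a'\pmod q$.
\end{enumerate}
Each vertex lies in only one set $H_j^i$, so it has out-degree at most $2k$.
Hence the edges of the first two kinds form a $4k$-degenerate graph, which is the union of four fragile graphs.
The edges of the third kind lie in disjoint cliques of order at most $q\lceil k/q\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $\alpha=0.525$.
Baker, Harman, and Pintz \cite{BHP01} proved that $[y-y^\alpha,y]$ contains a prime for all large $y$.
So there is an absolute integer constant $K_0\ge12$ such that for every $t\ge K_0$, some prime $q$ satisfies
\[
t/3\le q\le t/3+t^\alpha\le t/2.
\]
We show by induction on $n\ge k$ that
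\begin{equation}\label{rec}
f(n)\le\frac{n}{3k-1}+K_0t^\alpha,\qquad\text{where } t=n/k.
\end{equation}
If $t\le K_0$, then $f(n)\le K_0$ by Proposition~\ref{basic}(4).
Otherwise, take $q$ as above, so that $n\le3kq$, and apply Lemma~\ref{planes}.
If $q\le k$, then $q\lceil k/q\rceil\le2k$ and $f(2k)\le2$, so $f(n)\le q+6\le t/3+7t^\alpha$.
If $q>k$, then the induction hypothesis and $q/k\le t/4$ give
\[
f(n)\le q+4+\frac{q}{3k-1}+K_0(t/4)^\alpha\le\frac{n}{3k-1}+\Big(6+\frac{K_0}2\Big)t^\alpha.
\]
This proves \eqref{rec}.

Now let $n=\lfloor(3k-1)(c-K_0(3c)^\alpha)\rfloor$.
If $n\ge k$, then $n/k\le3c$ and \eqref{rec} give $f(n)\le c$, so $r_c(k+1)\ge n+1$.
This inequality is trivial if $n<k$. Hence we may take $K=6K_0$.
\end{proof}

\section{The case when $c$ is large}

In this section, $k$ is fixed, and implied constants may depend on $k$.
We write $\ex(n)=\ex(n,k)$ and $\rho=(3k-1)/2$. Our goal is the following theorem.

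\begin{theorem}\label{exact}
For all sufficiently large $n$, we have $f(n)=\lceil\binom n2/\ex(n)\rceil$.
\end{theorem}

There may be no edge to spare, so we must be able to make every color class a spanning extremal graph.
Most classes will consist of a bounded extremal graph with many copies of a fixed graph attached to it.

\begin{definition}
A {\bf patch} is a fragile graph $T$ with a specified independent $k$-set, called its {\bf root}, such that $e(T)=\rho(|T|-k)$.
To {\bf attach} $T$ to an independent $k$-set of another graph, we identify the root with that set by a bijection.
The join of a root and $K_k$ is a patch, which we call a {\bf block}.
\end{definition}

Attaching a patch adds $\rho$ edges for each new vertex. By Proposition~\ref{basic}(2), it preserves fragility.

\begin{obs}\label{period}
Let $\ell(n)=(3k-1)(n-k)-2\ex(n)$.
For large $n$, the value $\ell(n)$ depends only on the residue $r\in\{0,\dots,k-1\}$ of $n$ modulo $k$, and $0\le\ell(n)\le r(k-r)$.
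\end{obs}

\begin{proof}
Corollary~\ref{edges} gives $\ell(n)\ge0$.
The upper bound is Mader's example \cite{Mader79}: join an independent $k$-set to disjoint copies of $K_k$ and one $K_r$.
A large extremal graph has average degree less than $3k$, so it has an independent $k$-set, to which we can attach a block.
Hence $\ell(n+k)\le\ell(n)$. A non-increasing sequence of non-negative integers is eventually constant.
\end{proof}

We will use graphs whose vertices are divided into types.
The {\bf degree vector} of a vertex lists its number of neighbors of each type.
The {\bf edge vector} of the graph lists its number of edges for each unordered pair of types, equal types included.
The following is a special case of a theorem of Keevash \cite[Theorem 7.8]{KeevashII}, also stated as \cite[Theorem 3.2]{KeevashCD}.

\begin{theorem}[Keevash]\label{design}
Fix a graph $H$ with typed vertices and a constant $\Delta$, and let $N$ be sufficiently large.
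Take between $N/|H|$ and $N$ vertices of each type that occurs in $H$, and join two of them whenever $H$ has an edge with the same pair of types.
Let $G$ be obtained from this graph by deleting the edges of a subgraph of maximum degree at most $\Delta$. Suppose that
\begin{enumerate}
\item the degree vector of each vertex of $G$ is an integer combination of the degree vectors of the vertices of $H$ of the same type;
\item the edge vector of $G$ is an integer multiple of that of $H$.
\end{enumerate}
Then $E(G)$ can be partitioned into type-preserving copies of $H$.
\end{theorem}

We first construct a graph for which these divisibility conditions are easy to meet.

\begin{definition}
A {\bf gadget} is a graph $F$ with vertices of types $U$, $Y$, and $Z$, such that
\begin{enumerate}
\item no edge joins type $U$ to type $Z$;
\item the vertices of type $U$ induce a disjoint union of copies of $K_k$;
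\item we obtain a patch $F^+$ by adding a root and joining it completely to the vertices of type $U$.
\end{enumerate}
Its {\bf profile} is $p(F)=(v_U,v_Y,v_Z,e_{UY},e_{YZ},e_{ZZ})$, where the entries count the vertices and edges of the indicated types.
\end{definition}

A copy of $K_k$ of type $U$ is a gadget, and so is a disjoint union of gadgets.
We also obtain a gadget by attaching a patch to an independent $k$-set of a gadget and giving all new vertices type $Y$.
If that set has no vertex of type $U$, we may give them all type $Z$ instead. Let
\[
\Lambda=(k\Z)^3\times\Z^3,\qquad \mathbf t=\big(k-1,\ k,\ k,\ k(k-1),\ k^2,\ k^2/2\big).
\]

\begin{lemma}\label{gadget}
There are a gadget $F$ and a positive integer $L$ with the following properties.
\begin{enumerate}
\item $p(F)=L\mathbf t\in\Lambda$.
\item For each $\mathbf v\in\Lambda$ and all sufficiently large $m$, some gadget has profile $\mathbf v+m\,p(F)$.
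\item Assign to each vertex of $F$ the vector $(d_U,d_Y,d_Z,1)$, where $(d_U,d_Y,d_Z)$ is its degree vector.
The groups generated by these vectors for the types $U$, $Y$, and $Z$ are, respectively,
\[
\{((k-1)a,b,0,a):a,b\in\Z\},\qquad\Z^4,\qquad\{0\}\times\Z^3.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We need a second patch $T$.
Start with an independent $k$-set $I_0$ and attach $k$ blocks to it.
Let $I_1$ contain one new vertex from each of them, and attach $k-1$ blocks to $I_1$.
The root of $T$ consists of one vertex of $I_0$ and one new vertex from each of the last $k-1$ blocks.
The first root vertex has degree $k^2$, and the others have degree $2k-1$.

We also need a gadget $F_0$ with an independent set $R$ that contains $k$ vertices of each type.
Start with $2k$ copies of $K_k$ of type $U$.
Attach $2k$ blocks of type $Y$ to a transversal of $k$ of these cliques.
Then attach $k$ blocks of type $Z$ to a transversal of $k$ of the cliques of type $Y$.
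Let $R$ be a transversal of the $3k$ cliques to which nothing was attached.

Let $\mathcal F$ be the following finite list of gadgets: $K_k$ of type $U$, the gadget $F_0$, and all gadgets obtained from $F_0$ by attaching one block or one copy of $T$ to a subset of $R$, in the ways described before the lemma.

\emph{Degrees.}
Within $\mathcal F$, we can increase $d_Y$ at any vertex of $R$ by $k$ or by $2k-1$, without changing $d_U$ or $d_Z$.
The same holds for $d_Z$ at the vertices of $R$ of types $Y$ and $Z$.
Moreover, there are vertices of type $Y$ with $d_U=0$ and with $d_U=1$.
Since $\gcd(k,2k-1)=1$, the vertices of the members of $\mathcal F$ generate the groups in (3).
By the definition of a gadget, no gadget generates larger groups.

\emph{Profiles.}
Adding a clique of type $U$, or attaching a block to a subset of $R$, changes the profile by one of
\begin{align*}
\mathbf u&=k(1,0,0,0,0,0),\\
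\mathbf y(a,b)&=k(0,1,0,a,b,0) &&(a,b\ge0,\ a+b\le k),\\
\mathbf z(b)&=k\big(0,0,1,0,k-b,b+\tfrac{k-1}2\big)&&(0\le b\le k).
\end{align*}
Here $a$ and $b$ count the vertices of types $U$ and $Z$ in the subset.
These operations keep $R$ independent, so they can be repeated.

Let $\mathbf e_1,\dots,\mathbf e_6$ be the standard basis.
The group generated by the profiles of the members of $\mathcal F$ contains the vectors above.
Hence it contains $k$ times each of $\mathbf e_4$, $\mathbf e_5$, and $\mathbf e_6-\mathbf e_5$.
It also contains $(k-1)^2$ times each of these three vectors.
To see this, compare two attachments of $T$ that differ by exchanging root vertices of degrees $k^2$ and $2k-1$.
For $\mathbf e_4$, the exchanged positions have types $U,Y$ and the new vertices have type $Y$.
For $\mathbf e_5$ and $\mathbf e_6-\mathbf e_5$, the positions have types $Z,Y$ and the new vertices have type $Y$ and type $Z$, respectively.
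Thus the group contains $\mathbf e_4,\mathbf e_5,\mathbf e_6$, and therefore all of $\Lambda$.

\emph{Proportions.}
The vectors $\mathbf u$, $\mathbf y(0,0)$, $\mathbf y(k,0)$, $\mathbf y(0,k)$, $\mathbf z(0)$, $\mathbf z(k)$ form a basis of $\mathbb Q^6$.
Allowing fractional parameters, we have
\[
\mathbf t=\tfrac{k-1}{k}\,\mathbf u+\mathbf y\big(k-1,\tfrac12\big)+\mathbf z\big(\tfrac12\big).
\]
The point $(k-1,\frac12)$ is interior to the triangle of parameters of $\mathbf y$, and $0<\frac12<k$.
So all coordinates of $\mathbf t$ in this basis are positive.
Let $F'$ be the disjoint union of the members of $\mathcal F$.
For a large integer $L_0$, the coordinates of $\mathbf w=L_0\mathbf t-p(F')-p(F_0)$ are positive as well.
Let $D$ be a positive multiple of $2k$ that clears their denominators.
Then $F_0$ extends to a gadget with profile $p(F_0)+D\mathbf w$.

Let $F$ be the disjoint union of this gadget, $D-1$ copies of $F_0$, and $D$ copies of $F'$.
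Then (1) holds with $L=DL_0$, and (3) holds because $F$ includes $F'$.
For (2), write $\mathbf v$ as an integer combination of profiles of members of $\mathcal F$.
Take $m$ copies of $F$, and add or remove copies of these members according to the coefficients.
What remains is a disjoint union of gadgets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Let $c=\lceil\binom n2/\ex(n)\rceil$. Clearly $f(n)\ge c$, so we must cover $K_n$ by $c$ fragile graphs.
By Observation~\ref{period}, $n=(3k-1)c+O(1)$.
The same observation gives a fragile graph $Q$, depending only on $k$ and $n\bmod k$, such that
\begin{equation}\label{seed}
|Q|\equiv n\pmod k\qquad\text{and}\qquad\ex(n)=e(Q)+\rho(n-|Q|).
\end{equation}
We take $Q$ large enough that $|Q|\ge12k(36k+1)$ and $e(Q)\ge9k^2$.
Its average degree is less than $3k$, and we fix an independent $k$-set $I$ in it.

Choose $s$ with $0\le s<k(k-1)$ such that $k(k-1)$ divides $(k-1)c+1-s$, and let $c'=c-s$.
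Partition $V(K_n)$ into sets $U$, $Y$, $Z$ with
\[
|U|=(k-1)c+1-s,\qquad|Z|=kc'.
\]
Then $|Y|=kc+O(1)$ and $|Y|\equiv|Q|\pmod k$.
Partition $Z$ into $k$-sets $H_1,\dots,H_{c'}$.
We first construct $s$ of the color classes.

\begin{claim}\label{special}
There are $s$ edge-disjoint spanning fragile subgraphs of $K_n$, each of which has $\ex(n)$ edges, has maximum degree $O(1)$, has no edge between $U$ and $Z$, and induces a $(k-2)$-regular graph on $U$.
\end{claim}

To build one such graph, place $Q$ in $Y$, and attach blocks one at a time to independent subsets of $Y$.
At first, take the new vertices from $Y$, until exactly $|U|/(k-1)$ vertices of $Y$ remain.
Next, take one new vertex from $Y$ and $k-1$ from $U$ for each block.
Finally, take the new vertices from $Z$.
The congruences above show that this uses all vertices.

The first stage uses $(k-1)c+O(1)\ge n/6$ vertices.
So whenever the current graph has $N$ vertices, at least $N/6$ of them lie in $Y$.
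Its average degree is less than $3k$, so at least $N/12$ vertices of $Y$ have degree at most $36k$.
Since $N\ge|Q|$, these contain an independent $k$-set, and we attach the next block there.
The resulting graph has bounded degree, and it has $\ex(n)$ edges by \eqref{seed}.

We place $s$ copies of this graph, using permutations that preserve $U$, $Y$, and $Z$, by the exchange argument of Sauer and Spencer \cite{SS78}.
Let $G'$ be the union of the copies already placed, and let $G''$ be a copy sharing as few edges with $G'$ as possible.
Suppose a common edge has an end $u$.
As degrees are bounded, some $u'$ in the same part has distance at least $3$ from $u$ in $G'\cup G''$.
After exchanging $u$ and $u'$ in $G''$, no common edge meets $u$ or $u'$, and all other edges are unchanged.
This contradiction proves Claim~\ref{special}.

\medskip
\emph{Bounded parts of the other classes.}
The surplus $\sigma=c\cdot\ex(n)-\binom n2$ satisfies $0\le\sigma<\ex(n)\le c'e(Q)$.
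Choose spanning subgraphs $Q_1,\dots,Q_{c'}$ of $Q$ such that $\sum_i(e(Q)-e(Q_i))=\sigma$.
We will embed $Q_i$ with $I$ mapped onto $H_i$ and all other vertices in $Y$.
This already determines how many edges of each of the types $UY$, $YZ$, and $ZZ$ will lie neither in the $Q_i$ nor in the graphs of Claim~\ref{special}.
These numbers are
\[
k(k-1)c^2+O(c),\qquad k^2c^2+O(c),\qquad k^2c^2/2+O(c).
\]
Split each of them into $c'$ integers as equally as possible.
Let $\mathbf p_i$ have the $i$th parts as its last three coordinates, and
\[
|U|,\qquad|Y|-|Q|+k,\qquad|Z|-k
\]
as its first three. Then $\mathbf p_i\in\Lambda$ and $\mathbf p_i=c\,\mathbf t+O(1)$.

Let $F$ and $L$ be as in Lemma~\ref{gadget}.
The vectors $\mathbf p_i-\lfloor c/L\rfloor p(F)$ lie in a finite subset of $\Lambda$ that does not depend on $n$.
By Lemma~\ref{gadget}(2), there are an integer $m=c/L-O(1)$ and gadgets $F_1,\dots,F_{c'}$ of bounded order such that
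\begin{equation}\label{prof}
\mathbf p_i=p(F_i)+m\,p(F)\qquad\text{for all } i\in[c'].
\end{equation}

For $i=1,\dots,c'$ in turn, we embed the disjoint union of $Q_i$ and $F_i$ using only unused edges.
We place $Q_i$ as described above, and place each vertex of $F_i$ in the part named by its type.
Let $X_i\supseteq H_i$ be the image, and let $b=O(1)$ bound all the sizes $|X_i|$.
We choose the vertices of $X_i\setminus H_i$ one at a time, and never choose a vertex that has already been chosen $2b$ times.
This excludes at most $c/2$ vertices, and it keeps the maximum degree of the graph of used edges bounded.
Each part has at least $c-O(1)$ vertices.
So the next vertex can always be chosen distinct from those already in $X_i$, and joined to none of them by a used edge.
In the end, each vertex lies in at most $2b+1$ of the sets $X_i$, and no edge between $U$ and $Z$ has been used.

\medskip
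\emph{Completing the classes.}
As in Keevash's treatment of resolvable designs \cite{KeevashII}, we represent the colors by new vertices.
Let $C=[c']$ be a fourth part.
Let $G$ be the graph on $U\cup Y\cup Z\cup C$ that consists of the unused edges of $K_n$, except those between $U$ and $Z$, together with all edges $iv$ where $i\in C$ and $v\in V(K_n)\setminus X_i$.
Let $H$ be obtained from $F$ by adding one vertex of type $C$ adjacent to all other vertices.

\begin{claim}\label{divisible}
The graphs $G$ and $H$ satisfy the hypotheses of Theorem~\ref{design}.
\end{claim}

The graph $H$ has edges for all pairs of types except $UZ$ and $CC$, and $G$ differs from the corresponding complete graph by a graph of bounded degree.
The ratio of any two part sizes is at most $k+1<|H|$.

Consider the degree vectors.
By Lemma~\ref{gadget}(3), there is nothing to check in $Y$ or $Z$.
By \eqref{prof}, the degree vector of each $i\in C$ is $m$ times that of the vertex of type $C$ in $H$.
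If $u\in U$ lies in $a$ of the sets $X_i$, then $u$ has $c'-a$ neighbors in $C$, and its number of neighbors in $U$ is
\[
|U|-1-(k-2)s-(k-1)a=(k-1)(c'-a).
\]
This is the condition given by Lemma~\ref{gadget}(3).

Next we show that the edge vector of $G$ is $c'm$ times that of $H$.
For the types $CU$, $CY$, and $CZ$, this follows from the degrees in $C$.
For $UU$, it then follows from the degrees in $U$.
For $UY$, $YZ$, and $ZZ$, it follows from \eqref{prof} and the choice of the $\mathbf p_i$.
Only $YY$ remains, so it suffices to check that $e(G-C)=c'm\,e(F)$.
The disjoint union of $F_i$ and $m$ copies of $F$ is a gadget with $n-|Q|$ vertices, of which $|U|$ have type $U$. Hence
\[
e(F_i)+m\,e(F)+k|U|=\rho(n-|Q|)=\ex(n)-e(Q).
\]
Summing over $i$ and using the definition of $\sigma$, we obtain
\[
c'm\,e(F)=\binom n2-s\cdot\ex(n)-\sum_{i=1}^{c'}\big(e(Q_i)+e(F_i)\big)-|U||Z|=e(G-C).
\]
This proves Claim~\ref{divisible}.

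By Theorem~\ref{design}, $G$ decomposes into type-preserving copies of $H$.
For each $i\in C$, the copies through $i$ give $m$ vertex-disjoint copies of $F$ that cover $V(K_n)\setminus X_i$.
Let the $i$th color class consist of these copies, the graphs $F_i$ and $Q_i$, and all edges between $H_i$ and $U$.
It is obtained from $Q_i$ by attaching a patch to $H_i$, so it is fragile.
These $c'$ classes and the $s$ graphs of Claim~\ref{special} cover $K_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
For an integer $j$ with $0\le j\le k$, let $n_j=(3k-1)c-k-j$. Then
\[
2c\cdot\ex(n_j)-n_j(n_j-1)=c\big((j+1)(3k-1)-\ell(n_j)\big)-(k+j)(k+j+1).
\]
So for large $c$, we have $\binom{n_j}2\le c\cdot\ex(n_j)$ if and only if
\begin{equation}\label{jdef}
\ell(n_j)<(j+1)(3k-1).
\end{equation}
Let $j\ge0$ be the least integer satisfying \eqref{jdef}.
By Observation~\ref{period}, $j$ depends only on $k$ and $c\bmod k$.
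Since $\ell\le k^2/4$ for large arguments, we have $j\le\lfloor k^2/(12k-4)\rfloor$, which is $0$ when $k\le11$.
If $k\mid c$, then $k\mid n_0$ and $\ell(n_0)=0$, so again $j=0$.

By Theorem~\ref{exact}, $f(n_j)\le c$, so $r_c(k+1)\ge n_j+1$.
On the other hand, $\binom{n_j+1}2>c\cdot\ex(n_j+1)$.
This follows from the minimality of $j$ if $j\ge1$, and from \eqref{over} if $j=0$.
Thus both sides of \eqref{count} equal $n_j+1$.
\end{proof}

\section{Conclusion}

We have shown that $r_c(k+1)=(1+o(1))(3k-1)c$ as $c\to\infty$, uniformly in $k$.
For fixed $k$ and large $c$, the number of edges is the only obstruction to coloring $K_n$ without a monochromatic $(k+1)$-connected subgraph.

Several questions remain.
For $k\ge12$, the term $j$ in Theorem~\ref{main}(3) is determined through \eqref{jdef} by the $k$ eventual values of $\ell(n)$.
We have not computed all of these values, and we do not know whether $j$ is ever positive.
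Our proof also gives no explicit bound on how large $c$ must be.

The exponent $0.525$ in Theorem~\ref{main}(2) comes from the gaps between primes.
If $c-6$ is a prime not exceeding $k$, then Lemma~\ref{planes} gives $r_c(k+1)>3(c-6)k$.
It would be interesting to know whether $r_c(k+1)=(3k-1)c-O(k)$ holds for all $c$ and $k$.

Finally, our results do not determine the asymptotic value of $r_c(k+1)/k$ when $c$ is fixed and $k\to\infty$.
The case $c=2$ is of particular interest because of its connection with the problem of Bollob\'as and Gy\'arf\'as.

\end{document}
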